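\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\KK{\mathbb{K}}
\def\OO{\mathcal{O}}
\def\Upper{\mathcal{U}}
\def\veps{\varepsilon}
\def\val{\operatorname{val}}
\def\ord{\operatorname{ord}}
\def\Aut{\operatorname{Aut}}
\def\trop{\mathrm{trop}}

\begin{document}

\title[Polynomial solutions of exchange relations]
{Cluster algebras and polynomial solutions\\ of exchange relations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
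We show that every Laurent coefficient of a cluster monomial, in any
skew-symmetrizable cluster algebra, is the number of solutions of an
explicit system of equations. The equations are the exchange relations
of the transposed initial seed, and the unknowns are polynomials in one
variable. Each solution counts once. The same formula holds for all
theta functions and their products, in every chamber, with no
acyclicity, reachability or affineness assumption. We deduce a binomial
upper bound for the coefficients, a common domain of convergence for
all theta functions, and the convexity conjecture of Gross, Hacking,
Keel and Kontsevich for the duals of cluster varieties of full rank.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Berenstein, Fomin and Zelevinsky~\cite{bfz} attached to a seed its
upper bound, a ring defined by the $n$ exchange relations of that seed
alone. They pointed out that membership in this ring is easy to test,
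while its positive elements are hard to write down. Mutation produces
such elements, but only through a recursion that involves division. The
resulting coefficients are now known to be nonnegative~\cite{ls,ghkk}.
The subject of this paper is what they count.

Our answer uses nothing but the initial exchange matrix $B=(b_{ij})$.
Consider a cluster monomial with $g$-vector~$g$, and a vector
$\gamma\in\ZZ_{\ge0}^n$. Look for monic polynomials
$Q_1(s),\dots,Q_n(s)$ of degrees $\gamma_1,\dots,\gamma_n$, with
$sQ_1\cdots Q_n$ squarefree, such that for every~$i$
\[
Q_i\quad\text{divides}\quad
s^{[-g_i]_+}\prod_j Q_j^{[-b_{ij}]_+}
+t_i\,s^{[g_i]_+}\prod_j Q_j^{[b_{ij}]_+}.
\]
Here $[b]_+=\max(b,0)$, and the $t_i$ are small generic parameters. We
prove that the number of solutions that stay bounded as $t\to0$ is the
coefficient of $y^\gamma$ in the $F$-polynomial of the monomial.
Theorem~\ref{th:main} is the general statement. It covers all the theta
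functions of~\cite{ghkk}, including those that are infinite series, and
their products. For the constant term of a product the boundedness
condition disappears, and one counts all complex solutions
(Corollary~\ref{cor:constant-term}).

Other interpretations of these coefficients are known. For
skew-symmetric~$B$, those of cluster monomials are Euler
characteristics of quiver Grassmannians~\cite{dwz}. In general they are
weighted counts of broken lines~\cite{ghkk}, or sums of tropical counts
with rational weights of both signs~\cite{gps,cps,mandel-trop}. They
are also related to virtual counts of logarithmic
curves~\cite{gps,mandel-gw,ag,ab}. The closest result is that of Keel
and Yu~\cite{ky}, who obtain theta functions from honest counts of
non-archimedean curves in a smooth \emph{affine} log Calabi--Yau
variety. Many cluster varieties are not affine, even up to codimension
two, and Theorem~\ref{th:main} needs no such hypothesis. From~\cite{ky}
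we take the principle that a curve through a generic point is free.
Lemma~\ref{lem:free} is an elementary form of it, and the main new step
is to use it to exclude degenerations without affineness. Equations of
our type are known in physics as Bethe or vacuum equations~\cite{ns},
and their compatibility with quiver mutation was observed
in~\cite{bpz}. We have not seen the counting formula itself in the
literature.

Because the solutions are actual curves, the formula has consequences
that a virtual count does not give directly. B\'ezout's theorem bounds
each coefficient by a product of binomial coefficients
(Corollary~\ref{cor:bound}). Restricting a regular function to the
curves shows that its tropicalization is concave along broken lines
(Theorem~\ref{th:convexity}), as conjectured in
\cite[Conjecture~8.11]{ghkk}.

The limits of these results should be stated plainly. Positivity itself
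is not new, and we use the scattering diagram of~\cite{ghkk} and the
tropical formula of~\cite{mandel-trop}. We do not solve the problems
of~\cite{bfz} that ask when a cluster algebra is finitely generated and
when it equals its upper cluster algebra.

Section~\ref{sec:results} contains the statements and some examples.
Section~\ref{sec:proof-main} reduces the main theorem to two
propositions, which are proved in Sections~\ref{sec:proof-tropical}
and~\ref{sec:proof-regular}. The consequences are derived in
Section~\ref{sec:proof-consequences}.

\section{Laurent coefficients and polynomial solutions}
\label{sec:results}

\subsection{Theta functions}

Fix an $m\times n$ integer matrix $\tilde B=(b_{ij})$ of rank~$n$, and
positive integers $d_1,\dots,d_n$ with $d_ib_{ij}=-d_jb_{ji}$ for
$i,j\in[1,n]$. Let $\beta_1,\dots,\beta_n\in\ZZ^m$ be the columns
of~$\tilde B$. For $\gamma\in\ZZ_{\ge0}^n$ and $u\in\RR^m$, put
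\[
\beta(\gamma)=\sum_{j=1}^n\gamma_j\beta_j,\qquad
\varphi_\gamma(u)=\sum_{i=1}^n d_i\gamma_iu_i .
\]
Then
\begin{equation}
\label{eq:skew}
\varphi_\gamma(\beta(\gamma'))=-\varphi_{\gamma'}(\beta(\gamma)).
\end{equation}
A point of a real coordinate space is called \emph{generic} if its
coordinates are linearly independent over~$\QQ$.

We recall some facts from \cite[Sections~1, 3 and~4]{ghkk}. The cluster
scattering diagram is the consistent scattering diagram in $\RR^m$
whose incoming walls are the hyperplanes $u_i=0$, $i\in[1,n]$, with
functions $1+x^{\beta_i}$. Each of its walls lies in a hyperplane
$\varphi_\gamma=0$, and carries a power series in $x^{\beta(\gamma)}$
whose coefficients may be taken nonnegative. A broken line is a
piecewise linear path that comes from infinity and carries a monomial
on each segment. Its velocity is $-h$ where the monomial is $cx^h$. At
a wall, the monomial is multiplied by a term of a power of the wall
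function. The exponent of this power is a fixed multiple of
$|\varphi_\gamma(h)|$, and equals $|h_i|$ on the $i$th incoming wall.

For $g\in\ZZ^m$ and generic $\theta\in\RR^m$, the \emph{theta function}
\[
\vartheta_{g,\theta}
=\sum_{\gamma\in\ZZ_{\ge0}^n}c_\gamma(g,\theta)\,x^{g+\beta(\gamma)}
\]
is the sum of the final monomials of the broken lines that start with
$x^g$ and end at~$\theta$. By convention $\vartheta_{0,\theta}=1$. For
$\theta_1,\dots,\theta_n>0$ the series does not depend on~$\theta$ and
is denoted~$\vartheta_g$. The Laurent expansion of a cluster monomial
with $g$-vector~$g$ is~$\vartheta_g$.

\subsection{The counting theorem}

Let $\KK$ be an algebraically closed field with a valuation
$\val:\KK^*\to\RR$ that is trivial on~$\QQ^*$, and let $\OO$ be its
valuation ring. The field of Hahn series in $\veps$ over $\CC$ is an
example. Fix vectors $g_1,\dots,g_r\in\ZZ^m$, distinct numbers
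$z_1,\dots,z_r\in\QQ$, and a point $t\in(\KK^*)^m$. For polynomials
$Q_1,\dots,Q_n\in\KK[s]$, set
\[
M_i^\pm=\prod_{\nu=1}^r(s-z_\nu)^{[\pm g_{\nu,i}]_+}
\prod_{j=1}^nQ_j^{[\pm b_{ij}]_+},
\qquad
P_i=M_i^-+t_iM_i^+ .
\]

\begin{definition}
\label{def:solution}
A \emph{solution} of degree $\gamma$ is a tuple of monic polynomials
$Q_1,\dots,Q_n$ with $\deg Q_i=\gamma_i$ such that
\begin{enumerate}
\item the product $\prod_\nu(s-z_\nu)\prod_jQ_j$ is squarefree;
\item $Q_i$ divides $P_i$ for every $i\in[1,n]$.
\end{enumerate}
The solution is \emph{integral} if all the $Q_i$ lie in $\OO[s]$.
\end{definition}

Condition~(2) asks for polynomials $Q_i'$ with $Q_iQ_i'=P_i$. These are
the exchange relations for the transposed exchange matrix, with the
$s-z_\nu$ in the role of frozen variables. Given~(1), condition~(2)
says that the rational curve
\begin{equation}
\label{eq:curve}
Y(s)=t\cdot\prod_\nu(s-z_\nu)^{g_\nu}\prod_jQ_j(s)^{\beta_j}
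\end{equation}
satisfies $Y_i=-1$ at each root of~$Q_i$. Here and below, $c^\delta$
stands for $(c^{\delta_1},\dots,c^{\delta_m})$, and such tuples are
multiplied coordinatewise.

\begin{theorem}
\label{th:main}
Suppose that $\theta=\val(t)$ is generic. Then the number of integral
solutions of degree $\gamma$ is equal to the coefficient of
$x^{g_1+\cdots+g_r+\beta(\gamma)}$ in
$\vartheta_{g_1,\theta}\cdots\vartheta_{g_r,\theta}$.
\end{theorem}

Only the first $n$ rows of $\tilde B$ enter
Definition~\ref{def:solution}. Taking $r=1$, $z_1=0$ and principal
coefficients, we obtain a formula for the $F$-polynomials
of~\cite{fz4}, and hence for Laurent expansions with any coefficients.

\begin{corollary}
\label{cor:F}
Let $B$ be any skew-symmetrizable $n\times n$ matrix, and let
$\val(t_1),\dots,\val(t_n)$ be positive and linearly independent
over~$\QQ$. The coefficient of $y^\gamma$ in the $F$-polynomial of a
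cluster monomial with $g$-vector $g$ is the number of integral
solutions of degree~$\gamma$ for $r=1$, $z_1=0$, $g_1=g$.
\end{corollary}

\subsection{Consequences}

The first consequence involves no valuation.

\begin{corollary}
\label{cor:constant-term}
Suppose that $g_1+\cdots+g_r+\beta(\gamma)=0$, and let
$t_1,\dots,t_n\in\CC$ be algebraically independent. Then the constant
term of $\vartheta_{g_1}\cdots\vartheta_{g_r}$ is the number of
solutions of degree $\gamma$ in $\CC[s]$.
\end{corollary}

\begin{corollary}
\label{cor:bound}
Let $D_i$ be the larger of the two numbers
$[\pm g_i]_++\sum_j[\pm b_{ij}]_+\gamma_j$. For every generic~$\theta$,
\[
c_\gamma(g,\theta)\le\prod_{i=1}^n\binom{D_i}{\gamma_i}.
\]
Consequently, all the series $\vartheta_{g,\theta}$ converge absolutely
on the set where
$|x^{\beta_j}|<2^{-(|b_{1j}|+\cdots+|b_{nj}|)}$ for all~$j$.
\end{corollary}

General convergence results for wall-crossing structures appear
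in~\cite{ks}. The point here is the explicit bound, which is uniform
in~$\theta$.

Let $\Upper^\vee$ be the ring of those
$f\in\QQ[y_1^{\pm1},\dots,y_m^{\pm1}]$ that remain Laurent polynomials
under each of the $n$ substitutions
\[
y^p\mapsto y^p(1+y_i)^{\langle p,\beta_i\rangle},\qquad i\in[1,n].
\]
This is the upper bound for the Fock--Goncharov dual of the cluster
variety of~$\tilde B$, so it contains all regular functions on that
dual. For $f\ne0$, let $f^{\trop}(u)$ be the minimum of
$\langle p,u\rangle$ over the exponents $p$ of~$f$.

\begin{theorem}
\label{th:convexity}
For every nonzero $f\in\Upper^\vee$ and every broken line $\Gamma$, the
function $f^{\trop}\circ\Gamma$ is concave.
\end{theorem}

In the terminology of~\cite{ghkk}, $f^{\trop}$ is min-convex. This was
known for sums of global monomials~\cite{ghkk} and in the affine
case~\cite{ky}. For finite sums of theta functions it follows from the
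valuative independence and reciprocity theorems of~\cite{cmmm}.

\subsection{Examples}

In these examples $r=1$, $z_1=0$, and $\theta_1,\dots,\theta_n>0$.

\begin{example}
Let $b_{12}=2$, $b_{21}=-2$, $g=(-e,e)$ and $\gamma=(1,1)$. With
$Q_1=s-a$ and $Q_2=s-b$, the equations are
\[
a^e+t_1(a-b)^2=0,\qquad (b-a)^2+t_2b^e=0 .
\]
For $e=1$ there is one solution, $b=-t_2/(1-t_1t_2)^2$, $a=t_1t_2b$,
and it is integral. For $e=2$ we get two incompatible conditions
on~$a/b$, so there is none. This agrees with
$\vartheta_{(-1,1)}=(x_1^2+x_2^2+1)/(x_1x_2)$ and
$\vartheta_{(-2,2)}=\vartheta_{(-1,1)}^2-2$.
\end{example}

\begin{example}
Let $b_{12}=3$, $b_{21}=-2$, $g=(-5,3)$ and $\gamma=(1,1)$. The
equations are $a^5+t_1(a-b)^3=0$ and $(b-a)^2+t_2b^3=0$. Putting
$\lambda=1-a/b$, we find
\[
b=-\lambda^2/t_2,\qquad \lambda(\lambda-1)^5=-t_1t_2^2 .
\]
Of the six solutions, only the one with $\lambda$ near $0$ is integral.
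So $c_\gamma(g,\theta)=1$.
\end{example}

\begin{example}
Let $b_{12}=b_{23}=b_{31}=2$, with $B$ skew-symmetric. Then
$Q_1=Q_2=Q_3=s-a$ satisfies condition~(2) for every~$a$. So
condition~(1) cannot be dropped. Families of this kind come from
oriented cycles, which are also what separates the lower bound from the
cluster algebra in~\cite{bfz}. Most of
Section~\ref{sec:proof-regular} is spent on showing that they do not
affect the count.
\end{example}

\subsection{Open problems}

\begin{problem}
Determine the Galois group of the set of solutions over
$\QQ(t_1,\dots,t_n)$.
\end{problem}

\begin{problem}
For a cluster monomial, is there a filtration of the ring of functions
on the integral solutions whose Hilbert series is the corresponding
coefficient of the quantum $F$-polynomial?
\end{problem}

\section{Proof of Theorem~\ref{th:main}}
\label{sec:proof-main}

We first label the roots and give each root its own parameter. The
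resulting system can be solved tropically. We then let the parameters
of equal color come together, and remove the solutions with repeated
roots by M\"obius inversion.

\subsection{Weighted sets}

A \emph{weighted set} is a finite set $A$ whose elements $\alpha$ have
a \emph{color} $i(\alpha)\in[1,n]$ and a \emph{weight}
$k_\alpha\in\ZZ_{>0}$. Let $\Aut A$ be the group of permutations that
preserve colors and weights. For $C\subset A$, let
$\gamma_C\in\ZZ_{\ge0}^n$ record the total weight of each color, and
put
\[
\delta_C=\beta(\gamma_C),\qquad \varphi_C=\varphi_{\gamma_C}.
\]
We write $\delta_\alpha$ and $\varphi_\alpha$ when $C=\{\alpha\}$, and
set $l_\alpha=d_{i(\alpha)}k_\alpha$. Thus
$\varphi_\alpha(u)=l_\alpha u_{i(\alpha)}$. Since $\tilde B$ has
rank~$n$, we have $\delta_C\neq0$ for $C\ne\emptyset$.

Let $\hat A$ be $A$ together with $r$ \emph{marked} indices~$\nu$, for
which we set $\delta_\nu=g_\nu$ and $a_\nu=z_\nu$. For
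$C\subset\hat A$, put $\delta_C=\sum_{\alpha\in C}\delta_\alpha$. Let
$X_A$ be the variety over $\QQ$ of tuples $a=(a_\alpha)_{\alpha\in A}$
such that no $a_\alpha$ equals a $z_\nu$, and $a_\alpha\ne a_{\alpha'}$
whenever the colors differ. Define $\Psi:X_A\to\mathbb{G}_m^A$ by
\begin{equation}
\label{eq:Psi}
\Psi_\alpha(a)=\prod_{\alpha'\in\hat A-\{\alpha\}}
(a_\alpha-a_{\alpha'})^{-\delta_{\alpha',\,i(\alpha)}}.
\end{equation}
Factors with $i(\alpha')=i(\alpha)$ have exponent zero and are omitted.
The equation $Y_{i(\alpha)}(a_\alpha)=-1$ becomes
$\Psi_\alpha(a)=-t_{i(\alpha)}$.

By~\eqref{eq:skew}, the factors with both indices in $C$ cancel up to
sign in the following product. For every $C\subset A$,
\begin{equation}
\label{eq:product}
\prod_{\alpha\in C}\Psi_\alpha(a)^{l_\alpha}
=\pm\prod_{\alpha\in C}\ \prod_{\alpha'\in\hat A-C}
(a_\alpha-a_{\alpha'})^{-\varphi_\alpha(\delta_{\alpha'})}.
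\end{equation}

\subsection{The local degree}

The point $(\theta_{i(\alpha)})\in\RR^A$ lies on none of the
hyperplanes $\sum_{\alpha\in C}l_\alpha u_\alpha=0$,
$\emptyset\ne C\subset A$. Let $\sigma$ be the open chamber of this
arrangement that contains it. The closure of $\sigma$ is a pointed
rational cone. Let $W\supset\mathbb{G}_m^A$ be the corresponding affine
toric variety, and $o\in W$ its fixed point. A point
$\tau\in(\KK^*)^A$ with $\val\tau\in\sigma$ is an $\OO$-point of $W$
that reduces to~$o$.

Let $Z\subset\mathbb{A}^A\times W$ be the closure of the graph
of~$\Psi$. Call $\tau\in(\KK^*)^A$ \emph{regular} if every point
$(a,\tau)\in Z(\KK)$ has $a\in X_A$, and $\Psi$ is \'etale at each
such~$a$.

\begin{lemma}
\label{lem:degree}
If $(a,o)\in Z$, then every $a_\alpha$ is one of the~$z_\nu$. There is
an integer $n_A$ such that, for every $\KK$ and every regular $\tau$
with $\val\tau\in\sigma$, the equation $\Psi(a)=\tau$ has exactly $n_A$
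solutions $a\in X_A(\KK)\cap\OO^A$.
\end{lemma}

\begin{proof}
Let $C$ be the set of $\alpha$ with $a_\alpha\notin\{z_1,\dots,z_r\}$.
The right-hand side of~\eqref{eq:product} is regular and nonzero
at~$a$. If $C\ne\emptyset$, then either
$\prod_{\alpha\in C}\tau_\alpha^{l_\alpha}$ or its inverse is a regular
function on $W$ that vanishes at~$o$. This is a contradiction, so
$C=\emptyset$.

Thus the fiber of $Z$ over $o$ is finite. Let $H$ be the henselization
of the local ring of $W$ at~$o$. It is a domain, since $W$ is normal.
The product $H'$ of the henselizations of the local rings of $Z$ at the
points of this fiber is a finite $H$-algebra. Let $n_A$ be its generic
rank.

As $\OO$ is henselian, $\tau$ defines a homomorphism $H\to\OO$. The
points $(a,\tau)\in Z$ with $a\in\OO^A$ correspond to its extensions
$H'\to\OO$, or equivalently $H'\to\KK$. If $\tau$ is regular, then $H'$
is \'etale over $H$ at the kernel of $H\to\OO$. In particular it is
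free there, of rank $n_A$, and there are exactly $n_A$ extensions.
\end{proof}

\subsection{The tropical formula}

Fix $g\in\ZZ^m$ and a weighted set~$A$. Add a single marked index $0$
with $\delta_0=g$. Consider a rooted binary tree $T$ whose leaves are
labeled by $A\sqcup\{0\}$. It has $|A|$ internal vertices. At such a
vertex $v$, let $C_v$ and $C_v'$ be the sets of leaves of the two
branches, named so that $0\notin C_v$. Put
\begin{equation}
\label{eq:mult}
\operatorname{mult}(T)=\prod_v|\varphi_{C_v}(\delta_{C_v'})|
\Big/\prod_{\alpha\in A}l_\alpha .
\end{equation}
Write $\alpha\wedge\alpha'$ for the last common ancestor of $\alpha$
and~$\alpha'$.

Choose a generic point $(\theta_\alpha)\in\RR^A$ close to
$(\theta_{i(\alpha)})$. Call $T$ \emph{realizable} if there are numbers
$\rho_v>0$, strictly increasing away from the root, such that
\begin{equation}
\label{eq:tropical}
\theta_\alpha=-\sum_{\alpha'\ne\alpha}
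\delta_{\alpha',\,i(\alpha)}\;\rho_{\alpha\wedge\alpha'}
\qquad(\alpha\in A).
\end{equation}
Placing $v$ at $\theta+\sum_{\alpha'}\rho_{v\wedge\alpha'}\delta_{\alpha'}$
then turns $T$ into a tropical disk that ends at~$\theta$. Its leaf $0$
has direction~$g$, and its leaf $\alpha$ lies in a small generic
translate of the wall $u_{i(\alpha)}=0$. Let $T_A(g)$ be the sum of
$\operatorname{mult}(T)$ over the realizable trees, with
$T_\emptyset(g)=1$.

We use the following known result. It is the tropical formula for theta
functions in \cite[Section~3]{mandel-trop}, which builds
on~\cite{gps,cps}.

\begin{proposition}
\label{pr:mandel}
Summing over isomorphism classes of weighted sets, we have
\[
\vartheta_{g,\theta}=\sum_A\frac{T_A(g)}{|\Aut A|}\,
\prod_{\alpha\in A}\frac{(-1)^{k_\alpha-1}}{k_\alpha}\;x^{g+\delta_A}.
\]
\end{proposition}

Let us match the normalizations. In~\cite{mandel-trop} the weight of a
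disk is an iterated Lie bracket. Let $V_C$ be the derivation
$x^h\mapsto\varphi_C(h)\,x^{h+\delta_C}$. The logarithm of the $i$th
initial wall-crossing is the sum over $k\ge1$ of
$\frac{(-1)^{k-1}}{k}V_\alpha/l_\alpha$, where $\alpha$ has color $i$
and weight~$k$. By~\eqref{eq:skew},
$[V_C,V_{C'}]=\varphi_C(\delta_{C'})V_{C\sqcup C'}$ for disjoint $C$
and~$C'$. So a vertex $v$ contributes $|\varphi_{C_v}(\delta_{C_v'})|$,
whether it is a bracket or an action on the monomial carried by the
path from the leaf~$0$. This gives~\eqref{eq:mult}.

\subsection{Completion of the proof}

The next two propositions are proved in
Sections~\ref{sec:proof-tropical} and~\ref{sec:proof-regular}.

\begin{proposition}
\label{pr:tropical}
We have
$n_A=\sum T_{A_1}(g_1)\cdots T_{A_r}(g_r)$, where the sum is over all
ordered decompositions $A=A_1\sqcup\cdots\sqcup A_r$.
\end{proposition}

\begin{proposition}
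\label{pr:regular}
If $t_1,\dots,t_m$ are algebraically independent over~$\QQ$, then the
point $\tau=(-t_{i(\alpha)})_{\alpha\in A}$ is regular.
\end{proposition}

Since $\theta$ is generic, the $t_i$ are algebraically independent. By
Lemma~\ref{lem:degree} and Proposition~\ref{pr:regular}, the system
$\Psi_\alpha(a)=-t_{i(\alpha)}$ has $n_A$ solutions in
$X_A(\KK)\cap\OO^A$. Let $n_A^\circ$ be the number of those whose
coordinates are distinct.

For a partition $\pi$ of $A$ into blocks of one color, let $A/\pi$ be
the set of blocks, each weighted by its total weight. A solution whose
coordinates coincide exactly along the blocks of $\pi$ is the same as a
solution for $A/\pi$ with distinct coordinates. Hence
\begin{equation}
\label{eq:partitions}
n_A=\sum_\pi n^\circ_{A/\pi}.
\end{equation}

Let $A_\gamma$ have $\gamma_i$ elements of color~$i$, all of weight
one, and put $\gamma!=\prod_i\gamma_i!$. The number of integral
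solutions of degree $\gamma$ is $n^\circ_{A_\gamma}/\gamma!$. We
invert~\eqref{eq:partitions}. In the M\"obius function of the partition
lattice, a block of size $k$ contributes $(-1)^{k-1}(k-1)!$. The number
of partitions of $A_\gamma$ with quotient isomorphic to $A$ is
$\gamma!/(|\Aut A|\prod_\alpha k_\alpha!)$. Therefore
\[
\frac{n^\circ_{A_\gamma}}{\gamma!}
=\sum_{A:\ \gamma_A=\gamma}\frac{n_A}{|\Aut A|}
\prod_{\alpha\in A}\frac{(-1)^{k_\alpha-1}}{k_\alpha}.
\]
By Propositions~\ref{pr:tropical} and~\ref{pr:mandel}, and the product
rule for exponential generating functions, the right-hand side is the
coefficient of $x^{g_1+\cdots+g_r+\beta(\gamma)}$ in
$\vartheta_{g_1,\theta}\cdots\vartheta_{g_r,\theta}$.
Theorem~\ref{th:main} follows. \qed

\section{Proof of Proposition~\ref{pr:tropical}}
\label{sec:proof-tropical}

Take for $\KK$ the field of Hahn series, and let
$\tau_\alpha=\veps^{\theta_\alpha}$ with $(\theta_\alpha)\in\sigma$
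generic. The $\tau_\alpha$ are algebraically independent. The
complement of the graph in $Z$ has dimension less than~$|A|$, and the
characteristic is zero, so $\tau$ is regular. We count the solutions of
$\Psi(a)=\tau$ in~$\OO^A$.

By Lemma~\ref{lem:degree}, each coordinate of a solution is congruent
to some~$z_\nu$. This gives a decomposition
$A=A_1\sqcup\cdots\sqcup A_r$. The coordinates are distinct, since
$a_\alpha=a_{\alpha'}$ would force $\tau_\alpha=\tau_{\alpha'}$. The
valuations of the differences within $A_\nu\sqcup\{\nu\}$ define a
rooted tree, with numbers $\rho_v>0$ such that
$\val(a_\alpha-a_{\alpha'})=\rho_{\alpha\wedge\alpha'}$. Differences
between distinct parts are units. Taking valuations in
$\Psi(a)=\tau$, we obtain~\eqref{eq:tropical} for each of the $r$
trees.

Write these equations as $(\theta_\alpha)=L\rho$, with $L$ an integer
matrix. A generic point lies in no proper rational subspace. Hence
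there are $|A|$ internal vertices in all, and $\det L\ne0$. So the
trees are binary and realizable, and they determine~$\rho$.

Conversely, fix a decomposition and realizable trees. For each internal
vertex $v$, choose leaves $\alpha\in C_v$ and $\alpha'\in C_v'$, and
put $w_v=a_\alpha-a_{\alpha'}$. The $w_v$ form an affine coordinate
system. Any difference of two leaves separated at $v$ equals $\pm w_v$
plus an integer combination of the $w_{v'}$ with $v'$ a proper
descendant of~$v$. Thus the points with the given trees are those with
$\val w_v=\rho_v$ for all~$v$. On this set,
\[
\Psi_\alpha=c_\alpha\prod_v w_v^{L_{\alpha v}}\cdot
(1+\text{terms of positive valuation}),\qquad c_\alpha\in\QQ^*.
\]
After the substitution $w_v=\veps^{\rho_v}\bar w_v$, the system reduces
to a monomial system with $|\det L|$ simple solutions in the torus. By
Hensel's lemma each of them lifts uniquely.

It remains to compute $\det L$. The matrix is block diagonal, so we
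treat one tree~$T$. Multiply the row $\alpha$ by~$l_\alpha$. Its entry
in the column $v$ is then $-\varphi_\alpha(\delta_{C'})$ if $\alpha$
descends from~$v$, where $C'$ is the branch at $v$ that does not
contain~$\alpha$. Otherwise the entry is zero. Now pass to the sums of
the rows over the sets~$C_v$. This change is unimodular: going down the
tree, one sees that the indicator vectors of the $C_v$ generate those
of all unmarked branches, including the single leaves.

By~\eqref{eq:skew}, the sum over $C_v$ vanishes in every column
belonging to a vertex inside that branch. So it is supported on $v$ and
its ancestors, and its entry at $v$ is
$-\varphi_{C_v}(\delta_{C_v'})$. The new matrix is triangular, and
$|\det L|=\operatorname{mult}(T)$. \qed

\section{Proof of Proposition~\ref{pr:regular}}
\label{sec:proof-regular}

In this section $\KK$ is regarded as an abstract algebraically closed
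field, and its valuation plays no role.

\subsection{A lemma on rational functions}

Let $V$ be a finite-dimensional $\KK$-vector space. Suppose given
distinct points $p_1,\dots,p_N\in\KK$, nonzero vectors $\delta_j\in V$,
nonzero covectors $\chi_j\in V^*$ with $\chi_j(\delta_j)=0$, and
scalars~$c_j$. Let $E$ be the space of functions
\[
\xi(z)=\xi(\infty)+\sum_{j=1}^N\frac{\lambda_j(\xi)\,\delta_j}{z-p_j},
\qquad \xi(\infty)\in V,\quad\lambda_j(\xi)\in\KK,
\]
such that
\begin{equation}
\label{eq:E}
\chi_j(\xi)(p_j)=c_j\lambda_j(\xi)\qquad(j\in[1,N]).
\end{equation}
The left-hand side makes sense because $\chi_j(\xi)$ has no pole
at~$p_j$.

\begin{lemma}
\label{lem:free}
Suppose that $\xi\mapsto\xi(\infty)$ maps $E$ onto~$V$. Then:
\begin{enumerate}
\item[(a)] this map is bijective;
\item[(b)] $\xi\mapsto\xi(p)$ maps $E$ onto $V$ for each
$p\notin\{p_1,\dots,p_N\}$;
\item[(c)] if $\chi(\delta_j)=0$ and $\chi(\xi)(p_j)=c\lambda_j(\xi)$
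for some $c$ and all $\xi\in E$, then $\chi$ is a multiple of~$\chi_j$;
\item[(d)] if $c_j=0$, then there is no $c$ such that
$\chi_j(\xi)'(p_j)=c\lambda_j(\xi)$ for all $\xi\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a square matrix whose columns are $\dim V$ elements of~$E$. Fix
$j$, and choose coordinates on $V$ such that the first takes the value
$1$ on $\delta_j$, the others vanish on~$\delta_j$, and the second
is~$\chi_j$. At $p_j$ the first row has at most a simple pole, with
residues $\lambda_j(\xi)$, and the other rows are regular. Subtract
$c_j(z-p_j)$ times the first row from the second. By~\eqref{eq:E} the
second row now vanishes at~$p_j$. Hence the determinant is regular at
every $p_j$ and at~$\infty$, so it is constant.

Choose the columns so that their values at $\infty$ form a basis. The
constant is then nonzero, which proves~(b). If $\xi(\infty)=0$, then
replacing any column by $\xi$ gives determinant zero, and $\xi=0$ by
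Cramer's rule. This proves~(a).

If (c) fails, take $\chi$ as the third coordinate. The same row
operation makes the third row vanish at~$p_j$ too. If (d) fails,
subtracting $c(z-p_j)^2$ times the first row makes the second row
vanish to order two. In both cases the determinant vanishes at~$p_j$, a
contradiction.
\end{proof}

\subsection{The tree of a degeneration}

Let $(a^0,\tau)\in Z(\KK)$, with $\tau_\alpha=-t_{i(\alpha)}$. This
point lies in the closure of the part of the graph where all
coordinates are distinct. So there are distinct series
$a_\alpha\in\KK[[\veps]]$, different from the $z_\nu$, with
$a_\alpha\equiv a^0_\alpha$ and $\Psi_\alpha(a)\equiv-t_{i(\alpha)}$
modulo~$\veps$. Let $\ord$ denote the order in~$\veps$.

We organize $\hat A$ into a tree. The \emph{top node} is $\hat A$, with
radius $0$ and center~$0$. The \emph{children} of a node $C$ of radius
$\rho_C$ are the classes of the relation
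$\ord(a_\alpha-a_{\alpha'})>\rho_C$ on~$C$. A child is \emph{marked} if
it contains a marked index; it contains at most one. The center $a_C$
of a child $C$ is one of its points, namely the marked one if there is
one. A child with at least two elements is again a node, and its radius
is the least order of a difference of its points. The \emph{position}
$p_j\in\KK$ of a child $C_j$ of $C$ is the reduction of
$\veps^{-\rho_C}(a_{C_j}-a_C)$. Distinct children have distinct
positions. The positions of marked children are rational numbers.

For a child $C$, define $w_C\in\ZZ^m$ and $t_C\in(\KK^*)^m$ by
\[
t\cdot\prod_{\alpha\in\hat A-C}(a_C-a_\alpha)^{\delta_\alpha}
=\veps^{w_C}\,t_C\cdot(1+O(\veps)).
\]
If $C$ is a node, put $u_C=w_C+\rho_C\delta_C$. For the top node, put
$t_C=t$ and $u_C=0$. For a child $C_j$ of a node $C$, we then have
\begin{equation}
\label{eq:child}
t_{C_j}=t_C\prod_{l\ne j}(p_j-p_l)^{\delta_{C_l}},
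\qquad
w_{C_j}=u_C-\rho_C\delta_{C_j}.
\end{equation}
In particular, if $C_j$ is a node, then
\begin{equation}
\label{eq:position}
u_{C_j}=u_C+(\rho_{C_j}-\rho_C)\,\delta_{C_j},
\qquad\rho_{C_j}>\rho_C .
\end{equation}
Apply~\eqref{eq:product} to an unmarked child~$C_j$. Comparing leading
terms, and using $\varphi_{C_j}(\delta_{C_j})=0$, we obtain
\begin{equation}
\label{eq:wall}
\varphi_{C_j}(u_C)=0,\qquad
\prod_{\alpha\in C_j}(t_{C_j})_{i(\alpha)}^{\,l_\alpha}=\pm1 .
\end{equation}

Since the $t_i$ are algebraically independent, there are derivations
$\partial_1,\dots,\partial_m$ of $\KK$ with $\partial_it_i=t_i$ and
$\partial_it_j=0$ for $j\ne i$. Below, $\partial$ ranges over these
derivations. For $y\in(\KK^*)^m$, let $\partial\log y\in\KK^m$ have
coordinates $\partial y_i/y_i$. By~\eqref{eq:wall},
\begin{equation}
\label{eq:wall-linear}
\varphi_{C_j}(\partial\log t_{C_j})=0
\quad\text{for every unmarked child }C_j .
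\end{equation}

To a node $C$ with children $C_j$ we attach the functions
\[
\xi_\partial(z)=\partial\log t_C-\sum_j\frac{(\partial p_j)\,\delta_{C_j}}{z-p_j},
\qquad
\eta(z)=\sum_j\frac{\delta_{C_j}}{z-p_j}.
\]
Marked children do not contribute to~$\xi_\partial$. Let $\chi$ be a
covector with $\chi(\delta_{C_j})=0$.
Differentiating~\eqref{eq:child} gives
\begin{equation}
\label{eq:linearized}
\chi(\partial\log t_{C_j})
=\chi(\xi_\partial)(p_j)-\chi(\eta)(p_j)\,\lambda_j(\xi_\partial).
\end{equation}
For a marked child it gives
$\partial\log t_{C_j}=\xi_\partial(p_j)$.

We will apply Lemma~\ref{lem:free} to the unmarked children of a node,
with $\delta_j=\delta_{C_j}$. We always choose covectors $\chi_j$ that
annihilate $\delta_{C_j}$ and all the $\partial\log t_{C_j}$, and we
always take $c_j=\chi_j(\eta)(p_j)$. By~\eqref{eq:linearized}, the
functions $\xi_\partial$ then satisfy~\eqref{eq:E}.

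\subsection{Exclusion of degenerations}

Call an unmarked child \emph{mixed} if it contains at least two colors.

\begin{lemma}
\label{lem:mixed}
Let $C$ be a mixed node such that $u_C$ is a positive multiple
of~$\delta_C$. Then $\delta_C$ and the vectors $\partial\log t_C$ span
a proper subspace of the hyperplane $V=\ker\varphi_C\subset\KK^m$.
\end{lemma}

\begin{proof}
These vectors lie in $V$ by~\eqref{eq:skew}
and~\eqref{eq:wall-linear}. We use induction on~$|C|$. Let $C_j$ be a
child of~$C$. By~\eqref{eq:wall} and the hypothesis,
$\varphi_{C_j}(\delta_C)=0$. Hence $\delta_{C_j}\in V$
by~\eqref{eq:skew}.

We claim that some nonzero $\chi_j\in V^*$ annihilates $\delta_{C_j}$,
$\delta_C$ and all the $\partial\log t_{C_j}$. If $\gamma_{C_j}$ is not
proportional to $\gamma_C$, take the restriction of~$\varphi_{C_j}$. If
it is proportional, then $C_j$ is mixed, $\ker\varphi_{C_j}=V$, and
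$u_{C_j}$ is a positive multiple of $\delta_{C_j}$
by~\eqref{eq:position}. The induction hypothesis then
provides~$\chi_j$.

Let $E$ be the corresponding space of $V$-valued functions. It contains
the $\xi_\partial$ and the constant function~$\delta_C$. It also
contains~$\eta$, by the choice of the~$c_j$. Since $\eta\ne0$ and
$\eta(\infty)=0$, Lemma~\ref{lem:free}(a) shows that evaluation at
$\infty$ does not map $E$ onto~$V$. Its image contains $\delta_C$ and
the $\partial\log t_C$, so the lemma follows.
\end{proof}

Now consider the top node. Take $V=\KK^m$ and $\chi_j=\varphi_{C_j}$,
and call the resulting space~$E_0$. The vectors
$\xi_\partial(\infty)=\partial\log t$ form a basis of~$V$. So
Lemma~\ref{lem:free} applies, and the $\xi_\partial$ form a basis
of~$E_0$.

\smallskip\noindent
\emph{Step 1: no child of the top node is mixed.}
Suppose that $C_j$ is mixed. By~\eqref{eq:position}, $u_{C_j}$ is a
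positive multiple of~$\delta_{C_j}$. Lemma~\ref{lem:mixed} gives a
covector $\chi$, not a multiple of $\varphi_{C_j}$, that annihilates
$\delta_{C_j}$ and all the $\partial\log t_{C_j}$. In view
of~\eqref{eq:linearized}, this contradicts Lemma~\ref{lem:free}(c).

\smallskip\noindent
\emph{Step 2: every marked child of the top node is a single index.}
Suppose that a marked child $C$ is a node. We have
$\partial\log t_C=\xi_\partial(z_\nu)$ for the corresponding~$\nu$, and
these vectors span $\KK^m$ by Lemma~\ref{lem:free}(b). So
Lemma~\ref{lem:free} applies also at the node~$C$, with $V=\KK^m$ and
$\chi_j=\varphi_{C_j}$. Let $E$ and $\eta$ now refer to this node.

Since $u_C=\rho_C\delta_C$ with $\rho_C>0$, equation~\eqref{eq:wall}
gives $\varphi_{C_j}(\delta_C)=0$ for each unmarked child $C_j$ of~$C$.
The marked child of $C$ has position~$0$. Consider
\[
\xi(z)=z\,\eta(z)-\delta_C=\sum_{j}\frac{p_j\,\delta_{C_j}}{z-p_j}.
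\]
We have $\lambda_j(\xi)=p_j$ and
$\varphi_{C_j}(\xi)(p_j)=p_jc_j$, so $\xi\in E$. Also $\xi\ne0$,
because $C$ has an unmarked child. But $\xi(\infty)=0$, which
contradicts Lemma~\ref{lem:free}(a).

\smallskip
Steps 1 and 2 say that $a^0\in X_A$. We return to the top node, whose
unmarked children $C_j$ are the groups of equal coordinates of~$a^0$.
Each has a single color $i_j$, and we rescale $\chi_j$ to be the
$i_j$th coordinate function. Then $c_j=\eta_{i_j}(p_j)$.

\smallskip\noindent
\emph{Step 3: $c_j\ne0$ for all~$j$.}
Suppose that $\eta_{i_j}(p_j)=0$, and apply $\partial$ to this
equality. Applying $\partial$ to the coefficients of $\eta$ gives the
derivative~$\xi_\partial'$. Hence
\[
(\xi_\partial)_{i_j}'(p_j)=\eta_{i_j}'(p_j)\,\lambda_j(\xi_\partial).
\]
As the $\xi_\partial$ span $E_0$, this contradicts
Lemma~\ref{lem:free}(d).

\smallskip\noindent
\emph{Step 4: $\Psi$ is \'etale at~$a^0$.}
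Let $(\dot a_\alpha)$ lie in the kernel of the differential. Let
$-\lambda_j$ be the average of the $\dot a_\alpha$ over $C_j$, taken
with weights~$k_\alpha$, and put
$\xi(z)=\sum_j\lambda_j\delta_{C_j}/(z-p_j)$. The logarithmic
derivative of~\eqref{eq:Psi} gives
\[
c_j\,\dot a_\alpha+\xi_{i_j}(p_j)=0\qquad(\alpha\in C_j).
\]
Averaging over $C_j$, we see that $\xi\in E_0$. Since $\xi(\infty)=0$,
we get $\xi=0$. Then $\dot a_\alpha=0$ for all $\alpha$, by Step~3.
Proposition~\ref{pr:regular} is proved. \qed

\section{Proofs of Corollaries~\ref{cor:constant-term}
and~\ref{cor:bound} and Theorem~\ref{th:convexity}}
\label{sec:proof-consequences}

\noindent
\textbf{Proof of Corollary~\ref{cor:constant-term}.}
The number of solutions is the same for all algebraically independent
$t_1,\dots,t_n$ in any algebraically closed field of characteristic
zero. So we may work in $\KK$, with $\theta=\val(t)$ generic and
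$\theta_1,\dots,\theta_n>0$. By Theorem~\ref{th:main}, it is enough to
show that every solution is integral.

Suppose not. Label the roots by $A=A_\gamma$, and let $C$ be the set of
roots of least valuation $\rho<0$. Taking valuations
in~\eqref{eq:product}, we find
\[
\varphi_C(\theta)=-\rho\,\varphi_C(\delta_{\hat A}-\delta_C).
\]
The right-hand side vanishes, since $\delta_{\hat A}=0$ and
$\varphi_C(\delta_C)=0$. This is impossible for generic~$\theta$. \qed

\medskip\noindent
\textbf{Proof of Corollary~\ref{cor:bound}.}
Take $r=1$ and $z_1=0$. Each $P_i$ is a nonzero polynomial in $s$ of
degree at most~$D_i$, so there are no solutions unless
$\gamma_i\le D_i$ for all~$i$. Regard $P_i$ as a polynomial in $s$ and
the roots of the $Q_j$. Its total degree is at most~$D_i$.

At a point with distinct roots, $Q_i$ divides $P_i$ if and only if the
divided differences of $P_i$ at the first $e$ roots of $Q_i$ vanish for
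$e=1,\dots,\gamma_i$. The $e$th of them has total degree at most
$D_i-e+1$. By Proposition~\ref{pr:regular}, each solution gives
$\gamma!$ isolated zeros of this square system. B\'ezout's inequality
now gives the bound. The convergence statement follows from
$\binom{D_i}{\gamma_i}\le2^{D_i}$ and
$D_i\le|g_i|+\sum_j|b_{ij}|\gamma_j$. \qed

\medskip
For Theorem~\ref{th:convexity} we need one more lemma.

\begin{lemma}
\label{lem:slope}
Let $0\ne f\in\Upper^\vee$, let $\theta$ be generic, and let $p$ be the
exponent of $f$ that minimizes $\langle p,\theta\rangle$. If
$c_\gamma(g,\theta)\ne0$, then
$f^{\trop}(g)\le\langle p,\,g+\beta(\gamma)\rangle$.
\end{lemma}

\begin{proof}
By Theorem~\ref{th:main} with $r=1$ and $z_1=0$, there is an integral
solution of degree $\gamma$ for some $t$ with $\val t=\theta$. By
Lemma~\ref{lem:degree} all its roots have positive valuation. Let
$Y(s)$ be the curve~\eqref{eq:curve}, and put $F(s)=f(Y(s))$.

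Let $a$ be a root of~$Q_i$. Write $f=\sum_kf_k$, where $f_k$ collects
the terms $y^{p'}$ with $\langle p',\beta_i\rangle=k$. Each such
monomial has order $k$ along the curve at $s=a$. For $k<0$, the
definition of $\Upper^\vee$ says that $(1+y_i)^{-k}$ divides~$f_k$, and
$1+Y_i$ vanishes at~$a$. So $F$ has no pole at~$a$. Hence $F$ is a
Laurent polynomial in~$s$, and its order at $s=0$ is at least
$f^{\trop}(g)$.

On the other hand, each $Q_j$ reduces to $s^{\gamma_j}$. So, with
respect to the Gauss valuation on $\KK(s)$, the function $F$ divided by
the constant $\prod_it_i^{p_i}$ reduces to a nonzero multiple of
$s^{\langle p,g+\beta(\gamma)\rangle}$. In particular this power of $s$
occurs in~$F$, and the inequality follows.
\end{proof}

\noindent
\textbf{Proof of Theorem~\ref{th:convexity}.}
The function $f^{\trop}$ is concave on straight segments, so we only
need to consider a bend. Suppose that the exponent changes from $h$ to
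$h+\beta(\gamma)$ at a point $u$ of a wall. Only finitely many walls
have functions that are nontrivial in degrees at most~$\gamma$.
Concavity is preserved under limits. We may therefore move the bend
slightly within the wall, and assume that $u$ is rational, that among
those finitely many walls only ones in the same hyperplane pass
through~$u$, and that $f^{\trop}$ is linear near $u$ on each side of
this hyperplane.

Let $p_-$ and $p_+$ be the exponents of $f$ that give $f^{\trop}$ on
the incoming and the outgoing side. Then
$\langle p_-,u\rangle=\langle p_+,u\rangle$. Since the velocity is
minus the exponent, we must show that
\begin{equation}
\label{eq:bend}
\langle p_-,h\rangle\le\langle p_+,\,h+\beta(\gamma)\rangle .
\end{equation}

Take $N$ large with $Nu\in\ZZ^m$, and put $g=h+Nu$. The point $g/N$ is
close to $u$ and lies on the incoming side, so
$f^{\trop}(g)=\langle p_-,g\rangle$. The vectors $g$ and $h$ have the
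same pairing with the normal of the wall. Hence a broken line that
starts with $x^g$ and reaches the wall near $u$ can make the same bend,
and then end at a generic point $\theta$ close to $u$ on the outgoing
side. All broken lines have positive coefficients, so
$c_\gamma(g,\theta)\ne0$. Lemma~\ref{lem:slope} gives
$\langle p_-,g\rangle\le\langle p_+,g+\beta(\gamma)\rangle$.
Subtracting $N\langle p_\pm,u\rangle$ from both sides, we
obtain~\eqref{eq:bend}. \qed

\end{document}
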